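\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\s}{s}
\DeclareMathOperator{\ehk}{e_{HK}}
\newcommand{\m}{\mathfrak m}
\newcommand{\N}{\mathbb N}
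\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathscr E}

\begin{document}

\title{Differential operators on direct summands of regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an F-finite domain which is a direct summand of a regular ring has finite F-representation type and a simple ring of differential operators. Smith and Van den Bergh had shown this for graded summands of polynomial rings. We also characterize the F-finite F-pure domains whose ring of differential operators is simple, and we show that strong F-regularity is not sufficient.
\end{abstract}

\maketitle

\section{Introduction}

All rings in this article are commutative, Noetherian, and of prime characteristic $p$, except for algebras built from endomorphisms. The letter $q$ always stands for $p^e$. If $M$ is an $R$-module, $F^e_*M$ denotes $M$ with $r\in R$ acting as $r^q$, and $R$ is \emph{F-finite} when $F_*R$ is finitely generated. We write $D(R)$ for Grothendieck's ring of differential operators on $R$.

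Hochster and Roberts \cite{HR} showed that good properties of a ring of invariants can be derived from a single fact: it is a direct summand of a regular ring. Levasseur and Stafford \cite{LS} asked whether the invariant ring of a linearly reductive group has a simple ring of differential operators. Smith and Van den Bergh \cite{SV} approached this as a question about direct summands, and for that purpose they introduced the following condition.

\begin{Definition}\label{FFRT}
An F-finite ring $R$ has \emph{finite F-representation type} (FFRT) if there is a finitely generated $R$-module $G$ such that every $F^e_*R$ is a direct summand of a finite direct sum of copies of $G$.
\end{Definition}

For a complete local ring this is the original definition: only finitely many isomorphism classes of indecomposable modules occur in the modules $F^e_*R$.

Smith and Van den Bergh proved that a \emph{graded} direct summand $R$ of a polynomial ring $S$ over a perfect field has FFRT, and that $D(R)$ is simple. The grading is central to their proof. Unless $S$ is module-finite over $R$, it can have infinitely many nonisomorphic indecomposable $R$-summands, and it is a bound on degrees that confines $F^e_*R$ to finitely many of them. To our knowledge, the problem for arbitrary direct summands of regular rings has remained open since. Finiteness theorems for $D$-modules were obtained separately for rings with FFRT \cite{TT} and for direct summands \cite{AHN}. Recent descent theorems for pure subrings concern the F-signature and klt singularities \cite{TY,AA}.

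Our first result settles the problem in prime characteristic. It needs no grading and no finiteness condition on $R\to S$, and the splitting may be weakened to purity.

\begin{Theoremx}\label{A}
Let $R$ be an F-finite domain which admits a pure homomorphism to a regular ring.
\begin{enumerate}
\item (Theorem~\ref{descent}) The ring $R$ has FFRT.
\item (Theorem~\ref{decomposition}) There are finitely generated modules $M_0,\dots,M_r$ such that each $F^e_*R$ is a direct sum of copies of the $M_i$ and one further module, whose rank is bounded independently of $e$. If $R$ is local, the further module can be omitted.
\item (Corollary~\ref{summand simple}) The ring $D(R)$ is simple. Moreover, for each nonzero $c\in R$ there are $\xi_1,\xi_2,\eta_1,\eta_2\in D(R)$ with $\xi_1c\eta_1+\xi_2c\eta_2=1$.
\item (Corollary~\ref{rational}) The F-signature and the Hilbert--Kunz multiplicity of $R$ are rational.
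\end{enumerate}
\end{Theoremx}

A second question left open by \cite{SV} is whether FFRT is needed for simplicity. Smith \cite{Sm} showed that an F-finite F-pure domain is simple as a $D(R)$-\emph{module} exactly when it is strongly F-regular. One might hope that the same condition makes $D(R)$ a simple \emph{ring}. We show that it does not, and that the sufficient condition of Smith and Van den Bergh is also necessary.

\begin{Definition}\label{rank}
Let $R$ be an F-finite domain. An operator $\delta\in D(R)$ is an $R$-linear endomorphism of $F^e_*R$ for all $e\gg0$. Its \emph{normalized rank} $\rk(\delta)$ is the rank of this endomorphism divided by the rank of $F^e_*R$. This number does not depend on $e$.
\end{Definition}

\begin{Theoremx}\label{B}
Let $R$ be an F-finite domain.
\begin{enumerate}
\item (Theorem~\ref{converse}) If $D(R)$ is simple, then $R$ has FFRT.
\item (Theorem~\ref{converse}) If $R$ is F-pure, then $D(R)$ is simple if and only if $R$ is strongly F-regular and has FFRT.
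\item (Theorem~\ref{count}) Suppose that $R$ is strongly F-regular with FFRT, and let $\delta\in D(R)$. The equation $\sum_{i=1}^n\xi_i\delta\eta_i=1$ has a solution in $D(R)$ if $n\rk(\delta)>1$, and has none if $n\rk(\delta)<1$.
\item (Example~\ref{threefold}) For every $p$ there is a strongly F-regular hypersurface of dimension three whose ring of differential operators is not simple.
\end{enumerate}
\end{Theoremx}

Part (3) is a counterpart of Stafford's theorem \cite{St} that two terms suffice for any nonzero element of a Weyl algebra in characteristic zero.

The proofs have a local part and a global part. Locally, we replace the degree bound by the length of a submodule of $H^d_\m(S)$. This length becomes finite once $S$ is localized at a minimal prime of the support of $H^d_\m(S)$, and strong F-regularity guarantees that $R$ still splits off after this localization.

Globally, we use the idea by which De Stefani, Polstra, and Yao \cite{DPY1} globalized the F-signature: basic element theory turns local splittings into global ones at a cost of about $\dim(R)$ summands, and this cost is negligible beside the rank of $F^e_*R$. They apply the idea to free summands. We apply it to all summands of $F^e_*R$ at once, and to maps as well as modules. This gives Theorem~\ref{A}(2) and Theorem~\ref{B}(3), from which we deduce simplicity. Once FFRT is known, simplicity without the bound on $n$ can also be obtained by the argument of \cite{SV}. We do not address the question of Levasseur and Stafford in characteristic zero.

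Section~\ref{Background} collects the results we quote. Section~\ref{Pure} proves that FFRT descends to pure subrings. Section~\ref{Global} describes $F^e_*R$ when the Krull--Schmidt theorem is unavailable. Section~\ref{Simple} treats differential operators and ends with the three-dimensional example.

\section{Background}\label{Background}

We write $X\mid Y$ if $X$ is isomorphic to a direct summand of $Y$. The class of modules $X$ with $X\mid G^{n}$ for some $n$ is denoted $\add(G)$. Length, minimal number of generators, and largest rank of a free summand are denoted $\lambda$, $\mu$, and $\frk$. The residue field at a prime $P$ is $\kappa(P)$.

\subsection{F-finite rings}
Let $R$ be F-finite. Then $R$ has finite dimension, and $F^e_*$ commutes with localization and completion. If $R$ is a domain, define $\gamma$ by $\rank(F_*R)=p^\gamma$. The functor $F^e_*$ multiplies ranks of modules and of maps by $q^\gamma$. One has $\gamma\geq\dim(R)$ by \cite[Proposition 2.3]{Ku}, so $\gamma>0$ unless $R$ is a perfect field.

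The ring $R$ is \emph{F-pure} if the Frobenius map $R\to F_*R$ splits. In that case $F^e_*R\mid F^{e+1}_*R$ for all $e$. It is \emph{strongly F-regular} if for each $c$ outside the minimal primes there are $e>0$ and $\varphi\in\Hom_R(F^e_*R,R)$ with $\varphi(F^e_*c)=1$. This property is local, passes to completions, and implies F-purity. A strongly F-regular local ring is a normal Cohen--Macaulay domain. See \cite{HH} for these facts.

\begin{Remark}\label{enlarge}
A regular local ring has completion $K[[y_1,\dots,y_n]]$ for some field $K$. It therefore has the faithfully flat extension $\overline K[[y_1,\dots,y_n]]$, which is complete, regular, and F-finite, and whose maximal ideal is the extension of the original one.
\end{Remark}

The next lemma is well known. We include a proof because $S$ need not be F-finite.

\begin{Lemma}\label{SFR}
Let $R$ be an F-finite domain and $R\to S$ a pure homomorphism. If $S$ is regular, or is an F-finite strongly F-regular domain, then $R$ is strongly F-regular.
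\end{Lemma}

\begin{proof}
In the second case, let $0\neq c\in R$. For some $e$ the map $R\to F^e_*S$ sending $1$ to $F^e_*c$ is pure. It factors through the corresponding map $R\to F^e_*R$, which is then pure and hence split.

In the first case we may assume that $(R,\m)$ is local. Let $E$ be the injective hull of $R/\m$, with socle generator $z$. Choose a prime $Q$ of $S$ containing the annihilator of the nonzero element $z\otimes1\in E\otimes_RS$. Then $E\to E\otimes_RS_Q$ is injective, so $R\to S_Q$ is pure. Remark~\ref{enlarge} now reduces us to the second case.
\end{proof}

\subsection{Differential operators}
For an F-finite ring one has
\[
D(R)=\bigcup_{e\geq0}D^{(e)},\qquad D^{(e)}=\End_R(F^e_*R),
\]
by \cite[Theorem 1.4.9]{Ye}; see also \cite{SV}. The inclusion $D^{(e)}\subseteq D^{(e+1)}$ sends $\delta$ to $F_*\delta$, which is the same additive map. These operators are linear over every perfect subfield of $R$.

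\subsection{Global F-invariants}

\begin{Theorem}[{\cite[Sections 3 and 4]{DPY1}}]\label{global invariants}
Let $R$ be an F-finite domain.
\begin{enumerate}
\item The limit $\s(R)=\lim_e\frk(F^e_*R)/q^\gamma$ exists and equals $\min_P\s(R_P)$. It is positive if and only if $R$ is strongly F-regular.
\item The limit $\ehk(R)=\lim_e\mu(F^e_*R)/q^\gamma$ exists and equals $\max_P\ehk(R_P)$.
\item If $M$ is a finitely generated torsion module, then $\mu(F^e_*M)=O(q^{\gamma-1})$.
\end{enumerate}
\end{Theorem}

\subsection{Basic element results}
In this subsection $R$ has finite dimension $d$. Let $M$ be finitely generated and let $\E\subseteq\Hom_R(M,R)$ be a submodule. Let $\frk_\E(M)$ be the largest $n$ for which there is a surjection $M\to R^n$ with all components in $\E$.

\begin{Theorem}[{\cite[Theorem C]{DPY2}}]\label{E-splitting}
We have $\frk_\E(M)\geq\min_P\frk_{\E_P}(M_P)-d$.
\end{Theorem}

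The cited theorem gives $\pi\in\E$ and $z\in M$ with $\pi(z)=1$ when the minimum exceeds $d$, and the form above follows by induction. Indeed, $M=Rz\oplus\ker\pi$ and $\E=R\pi\oplus\E'$, where $\E'$ consists of the maps in $\E$ that kill $z$. The local number is the rank of the pairing $\E\times M\to\kappa(P)$, so it drops by exactly one on passing to $\ker\pi$ and $\E'$.

\begin{Theorem}[{\cite[Theorems 8.2 and 9.3]{Ba}}]\label{Bass}
Let $\Lambda$ be a module-finite $R$-algebra, not necessarily commutative. Let $V$ be a finitely generated projective $\Lambda$-module such that $\Lambda_P^{d+1}\mid V_P$ for all $P\in\Spec(R)$.
\begin{enumerate}
\item We have $\Lambda\mid V$.
\item If $V\oplus W\cong V'\oplus W$ with $W$ finitely generated and projective, then $V\cong V'$.
\end{enumerate}
\end{Theorem}

\begin{Remark}\label{projectivization}
Let $G$ be a finitely generated $R$-module and $\Lambda=\End_R(G)$. The functor $\Hom_R(G,-)$ identifies $\add(G)$ with the category of finitely generated projective right $\Lambda$-modules, compatibly with localization and completion. The Jacobson radical of $\Lambda_P$ contains $P\Lambda_P$, and the quotient by it is semisimple. Isomorphisms and the relation $\mid$ between finitely generated projective $\Lambda_P$-modules can be tested over this quotient. Hence cancellation holds in $\add(G_P)$, and the relation $\mid$ in $\add(G_P)$ can be tested after completion.
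\end{Remark}

\section{Finite F-representation type of pure subrings}\label{Pure}

We begin by showing that FFRT is a local property of F-pure rings.

\begin{Proposition}\label{local global}
Let $R$ be an F-finite ring. If $R$ is F-pure, the following are equivalent.
\begin{enumerate}
\item The ring $R$ has FFRT.
\item The ring $\widehat{R_P}$ has FFRT for every $P\in\Spec(R)$.
\item There is $e_0$ such that $F^e_*R\in\add(F^{e_0}_*R)$ for all $e$.
\end{enumerate}
Whether or not $R$ is F-pure, if $R_P$ is F-pure and has FFRT, then $R_g$ has FFRT for some $g\notin P$.
\end{Proposition}

\begin{proof}
For finitely generated $X$ and $Y$, we have $X\in\add(Y)$ if and only if the composition map
\[
\Hom_R(Y,X)\otimes_R\Hom_R(X,Y)\to\End_R(X)
\]
is surjective. So this condition is local, holds on an open set, and can be tested after completion. Thus the sets
\[
U_e=\{P\in\Spec(R)\mid F^{e+1}_*R_P\in\add(F^e_*R_P)\}
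\]
are open. Applying $F_*$ shows that $U_e\subseteq U_{e+1}$.

Suppose that $\widehat{R_P}$ is F-pure and has FFRT. The set of isomorphism classes of indecomposable summands of $F^e_*\widehat{R_P}$ increases with $e$ and lies in a fixed finite set. It therefore stabilizes, and $P\in U_e$ for some $e$. If $P\in\Spec(R_g)\subseteq U_e$, then the module $\bigoplus_{i\leq e}F^i_*R_g$ shows that $R_g$ has FFRT. Since FFRT passes to localizations and completions, this proves the last assertion.

If (2) holds, the sets $U_e$ cover $\Spec(R)$, so $U_{e_0}=\Spec(R)$ for some $e_0$. This gives (3) for $e\geq e_0$, and F-purity gives it for $e<e_0$. The implications (3)$\Rightarrow$(1)$\Rightarrow$(2) are clear.
\end{proof}

The following lemma is in substance Hochster's argument comparing solid closure with tight closure \cite{Ho}.

\begin{Lemma}\label{solid}
Let $(R,\m)$ be a complete F-finite strongly F-regular local ring of dimension $d$. If $T$ is an $R$-algebra with $H^d_\m(T)\neq0$, then $R\to T$ splits as a map of $R$-modules.
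\end{Lemma}

\begin{proof}
The Matlis dual of $H^d_\m(T)=T\otimes_RH^d_\m(R)$ is $\Hom_R(T,\omega_R)$, which is therefore nonzero. Since $\omega_R$ embeds in $R$, there are $\psi\in\Hom_R(T,R)$ and $t\in T$ with $c=\psi(t)\neq0$. Choose $\varphi\in\Hom_R(F^e_*R,R)$ with $\varphi(F^e_*c)=1$. The map $z\mapsto\varphi(F^e_*\psi(tz^q))$ from $T$ to $R$ is $R$-linear and sends $1$ to $1$.
\end{proof}

Let $(R,\m)$ be local of dimension $d>0$, and fix a system of parameters $\underline x=x_1,\dots,x_d$. For any $R$-module $M$ put
\[
M^{\lim}=\ker\Big(M\to H^d_\m(M),\quad z\mapsto\Big[\frac{z}{x_1\cdots x_d}\Big]\Big).
\]
This is the limit closure of $(\underline x)M$; see \cite{Hu}. Every $R$-linear map $M\to N$ carries $M^{\lim}$ into $N^{\lim}$. If $N$ is a finitely generated maximal Cohen--Macaulay module, then $N^{\lim}=(\underline x)N$. The next lemma takes the place of the degree bound of \cite{SV}.

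\begin{Lemma}\label{length}
Let $(R,\m)$ be complete local of dimension $d>0$. Let $T$ be an $R$-algebra and $G$ a $T$-module such that $\ell=\lambda_T(G/G^{\lim})$ is finite. Let $N$ be a finitely generated maximal Cohen--Macaulay $R$-module which is an $R$-module summand of $G^n$ for some $n$. Then $N$ has at most $\ell$ pairwise nonisomorphic indecomposable summands.
\end{Lemma}

\begin{proof}
Choose $R$-linear maps $\alpha_i:N\to G$ and $\be_i:G\to N$ with $\sum_i\beta_i\alpha_i=1_N$, and let $E=\End_R(N)$. For an $E$-submodule $U$ with $(\underline x)N\subseteq U\subseteq N$, define
\[
U^\sharp=\{z\in G\mid\beta(z)\in U\text{ for all }\beta\in\Hom_R(G,N)\}.
\]
Multiplication by an element of $T$ is an $R$-linear endomorphism of $G$, so $U^\sharp$ is a $T$-submodule. It contains $G^{\lim}$, because $\beta(G^{\lim})\subseteq N^{\lim}=(\underline x)N$ for every $\beta$.

Since $\beta\alpha_i\in E$ for every $\beta$, we have $\alpha_i(U)\subseteq U^\sharp$. It follows that $U=\sum_i\beta_i(U^\sharp)$. Thus $U\mapsto U^\sharp$ is injective and preserves inclusions, and
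\[
\lambda_E(N/(\underline x)N)\leq\ell.
\]

Write $N=\bigoplus_{j=1}^rN_j^{n_j}$, where the $N_j$ are indecomposable and pairwise nonisomorphic and $n_j>0$. Let $\epsilon_j\in E$ be the projection onto $N_j^{n_j}$. Since $R$ is complete, the quotient of $E$ by its radical is a product of $r$ simple rings, whose identity elements are the images of the $\epsilon_j$. By Nakayama's lemma, no $\epsilon_j$ kills $N/(\underline x)N$. So each of the $r$ simple $E$-modules is a composition factor of $N/(\underline x)N$, and $r\leq\ell$.
\end{proof}

To make $\ell$ finite we localize at a minimal prime of the support of a local cohomology module, a device familiar from \cite{HS}.

\begin{Theorem}\label{descent}
Let $R$ be an F-finite domain and $R\to S$ a pure homomorphism. Assume one of the following:
\begin{enumerate}
\item $S$ is regular;
\item $R$ is strongly F-regular, and $S$ is F-finite and has FFRT.
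\end{enumerate}
Then $R$ is strongly F-regular and has FFRT.
\end{Theorem}

\begin{proof}
By Lemma~\ref{SFR}, $R$ is strongly F-regular in both cases. The hypotheses persist when we localize at a prime of $R$. By Proposition~\ref{local global}, we may therefore assume that $(R,\m)$ is local, and it suffices to show that $\widehat R$ has FFRT. We may also assume that $d=\dim(R)>0$.

By purity $H^d_\m(R)$ embeds in $H^d_\m(S)$, so the latter is nonzero. Let $Q\in\Spec(S)$ be minimal in its support. Then $Q$ lies over $\m$, and $H^d_\m(S_Q)$ is a nonzero module in which every element is killed by a power of $Q$.

In case (1), let $T$ be the extension of $S_Q$ given by Remark~\ref{enlarge}. In case (2), let $T=\widehat{S_Q}$. In both cases $T$ is a complete local $\widehat R$-algebra, it is faithfully flat over $S_Q$, and its maximal ideal is $QT$. Hence $H^d_\m(T)$ is nonzero and each of its elements is killed by a power of $QT$. Moreover, there is a finitely generated $T$-module $G$ with $F^e_*T\in\add(G)$ for all $e$; in case (1) take $G=T$.

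The finitely generated $T$-module $G/G^{\lim}$ embeds in $H^d_\m(G)=G\otimes_TH^d_\m(T)$. It therefore has finite length, say $\ell$. By Lemma~\ref{solid}, $\widehat R$ is a direct summand of $T$. So for every $e$ there is $n$ such that
\[
F^e_*\widehat R\ \mid\ F^e_*T\ \mid\ G^n
\]
as $\widehat R$-modules. The module $F^e_*\widehat R$ is maximal Cohen--Macaulay. By Lemma~\ref{length}, its indecomposable summands fall into at most $\ell$ isomorphism classes. Since $\widehat R$ is F-pure, these sets of classes increase with $e$. Their union thus has at most $\ell$ elements, and $\widehat R$ has FFRT.
\end{proof}

The local argument in the next corollary is known; compare \cite{Se,Yao}.

\begin{Corollary}\label{rational}
If $R$ is as in Theorem~\ref{descent}, then $\s(R)$ and $\ehk(R)$ are rational.
\end{Corollary}

\begin{proof}
By Theorem~\ref{global invariants}, we may replace $R$ by the completion of one of its localizations, which has FFRT. Then $F_*$ acts by an integer matrix on the free abelian group generated by the finitely many indecomposable summands of the $F^e_*R$. Let $b_e$ be $\frk(F^e_*R)/q^\gamma$ or $\mu(F^e_*R)/q^\gamma$. It follows that $h(z)=\sum_eb_ez^e$ lies in $\mathbb Q(z)$. Hence $\lim_eb_e=\lim_{z\to1^-}(1-z)h(z)$ is rational.
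\end{proof}

\section{Global decompositions of Frobenius pushforwards}\label{Global}

In this section $R$ is an F-finite strongly F-regular domain with FFRT, and $d=\dim(R)$. We assume $\gamma>0$, since Theorems~\ref{A} and~\ref{B} are trivial for perfect fields. Fix $e_0$ as in Proposition~\ref{local global}(3), and set
\[
G=F^{e_0}_*R,\qquad\Lambda=\End_R(G).
\]
The class $\add(G)$ contains $R$ and is closed under $F_*$.

\begin{Lemma}\label{surplus}
Let $X,Y\in\add(G)$. If $X_P\oplus G_P^{d+1}\mid Y_P$ for all $P\in\Spec(R)$, then $X\mid Y$.
\end{Lemma}

\begin{proof}
We use Remark~\ref{projectivization}. Choose $X'$ with $X\oplus X'\cong G^n$. Then $G^{n+d+1}$ is locally a summand of $Y\oplus X'$. Apply Theorem~\ref{Bass}(1) $n$ times, using local cancellation at each step. This gives
\[
Y\oplus X'\cong G^n\oplus Z\cong(X\oplus Z)\oplus X'
\]
for some $Z$. By Theorem~\ref{Bass}(2), $Y\cong X\oplus Z$.
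\end{proof}

\begin{Lemma}\label{small}
Let $Y\in\add(G)$ have rank $n$. Then $Y_P\mid G_P^n$ for all $P$, and $Y\mid G^{n+d+1}$.
\end{Lemma}

\begin{proof}
The ring $\widehat{R_P}$ is a domain, and $\widehat{G_P}=F^{e_0}_*\widehat{R_P}$ is torsion-free over it. So $\widehat{Y_P}$ is a direct sum of at most $n$ indecomposable modules, each a summand of $\widehat{G_P}$. The first assertion follows by Remark~\ref{projectivization}, and the second by Lemma~\ref{surplus}.
\end{proof}

Next we show that finitely many integers control the local structure of a module in $\add(G)$ at all primes simultaneously. We order $\Z^s$ componentwise.

\begin{Lemma}\label{vector}
There are an integer $s$ and a function $v:\add(G)\to\N^s$, additive on direct sums, such that $v(X)\leq v(Y)$ if and only if $X_Q\mid Y_Q$ for all $Q\in\Spec(R)$.
\end{Lemma}

\begin{proof}
Fix a prime $P$. Write the quotient of $\Lambda\otimes_R\kappa(P)$ by its radical as a product $\prod_jB_j$ of simple algebras, and let $\overline\Lambda$ be the image of $\Lambda$ in this product. After inverting an element $h\notin P$, we may assume the following.
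\begin{enumerate}
\item The module $\Lambda/P\Lambda$ is torsion-free over $R/P$. The kernel of $\Lambda/P\Lambda\to\overline\Lambda$ is then nilpotent.
\item The ring $\overline\Lambda$ contains the identity element of each $B_j$. Then $\overline\Lambda=\prod_j\Lambda_j$, where $\Lambda_j\otimes_R\kappa(P)=B_j$.
\item Each $\Lambda_j$ is an Azumaya algebra over its center $Z_j$.
\end{enumerate}
For (3), note that $Z_j$ is a domain, finite over $R/P$, whose fraction field is the center of $B_j$. The Azumaya locus is a nonempty open subset of $\Spec(Z_j)$, and every nonzero ideal of $Z_j$ contains a nonzero element of $R/P$.

For $X\in\add(G)$, the module $\Hom_R(G,X)\otimes_\Lambda\Lambda_j$ is projective over the domain $Z_j$. Let $v_j(X)$ be its rank.

Let $Q\supseteq P$ be a prime with $h\notin Q$. The simple factors of the quotient of $\Lambda_Q$ by its radical are the algebras $\Lambda_j\otimes_{Z_j}\kappa(Q')$, where $Q'$ runs over the primes of the $Z_j$ above $Q$. Every $j$ occurs, by lying over. The base change of $\Hom_R(G,X)$ to such a factor has dimension $v_j(X)$ over $\kappa(Q')$. By Remark~\ref{projectivization}, $X_Q\mid Y_Q$ if and only if $v_j(X)\leq v_j(Y)$ for all $j$.

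By Noetherian induction, finitely many of the sets $V(P)\setminus V(h)$ cover $\Spec(R)$. Take the corresponding functions $v_j$ as the components of $v$.
\end{proof}

\begin{Theorem}\label{decomposition}
There are finitely generated $R$-modules $M_0,\dots,M_r$ such that for every $e$
\[
F^e_*R\cong M_0^{a_{0,e}}\oplus\cdots\oplus M_r^{a_{r,e}}\oplus N_e,
\]
where the modules $N_e$ fall into finitely many classes under local isomorphism. In particular, their ranks are bounded. If $R$ is local, one can take $N_e=0$.
\end{Theorem}

\begin{proof}
Let $g=v(G)$, and let $\Gamma\subseteq\Z^s$ be the subgroup generated by the image of $v$. By Gordan's lemma, the monoid $\Gamma\cap\N^s$ has finitely many nonzero generators $y_1,\dots,y_r$.

We claim that $y+(d+1)g$ is in the image of $v$ for every $y\in\Gamma\cap\N^s$. Write $y=v(X)-v(X')$. Then $v(X')+(d+1)g\leq v(X\oplus G^{d+1})$. By Lemmas~\ref{vector} and~\ref{surplus}, $X'$ is a summand of $X\oplus G^{d+1}$, and its complement proves the claim.

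For $e\geq e_0$, put $b_e=\frk(F^{e-e_0}_*R)$, so that $G^{b_e}\mid F^e_*R$. By Theorem~\ref{global invariants}(1), there is $\epsilon>0$ with $b_e\geq\epsilon q^\gamma$ for $e\gg0$. Write
\[
v(F^e_*R)=b_eg+\sum_{i=1}^rn_{i,e}y_i,\qquad n_{i,e}\in\N.
\]
Lemma~\ref{small} gives $v(F^e_*R)\leq q^\gamma g$. Hence $\sum_in_{i,e}\leq Cq^\gamma$, where $C$ is the sum of the coordinates of $g$.

Fix a positive integer $L$ with $(d+1)C/L\leq\epsilon/2$. Let $M_0=G$, and for $1\leq i\leq r$ use the claim to choose $M_i\in\add(G)$ with $v(M_i)=Ly_i+(d+1)g$. Set
\[
a_{i,e}=\lfloor n_{i,e}/L\rfloor\quad(1\leq i\leq r),\qquad
a_{0,e}=b_e-(d+1)\Big(1+\sum_{i=1}^ra_{i,e}\Big).
\]
For $e\gg0$ we have $a_{0,e}\geq\epsilon q^\gamma/2-(d+1)\geq0$, and
\[
v(F^e_*R)-\sum_{i=0}^ra_{i,e}v(M_i)=(d+1)g+\sum_{i=1}^r(n_{i,e}-La_{i,e})y_i.
\]
The right side is at least $(d+1)g$. So $\bigoplus_iM_i^{a_{i,e}}$ is a summand of $F^e_*R$ by Lemma~\ref{surplus}. Let $N_e$ be a complement. The right side takes only finitely many values, and modules with the same value of $v$ are locally isomorphic. For the finitely many remaining $e$, take $N_e=F^e_*R$.

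If $R$ is local, there are only finitely many $N_e$ up to isomorphism, and we add them to the list of the $M_i$.
\end{proof}

\begin{Question}
Can one take $N_e=0$ when $R$ is not local?
\end{Question}

\section{Simplicity of rings of differential operators}\label{Simple}

\subsection{Splitting through a map}
We keep the assumptions and notation of Section~\ref{Global} in this subsection.

Let $\alpha:X\to X'$ be a map of finitely generated $R$-modules. We write $Y\mid\alpha$ if there are maps $\iota:Y\to X$ and $\pi:X'\to Y$ with $\pi\alpha\iota=1_Y$. In that case
\[
X=\iota(Y)\oplus\ker(\pi\alpha)\qquad\text{and}\qquad X'=\alpha\iota(Y)\oplus\ker\pi.
\]
So $\alpha$ is isomorphic to $1_Y\oplus\alpha'$ for a map $\alpha'$ of rank $\rank(\alpha)-\rank(Y)$.

Fix a real number $\sigma$ with $0<\sigma<\s(R)$. The point of the next lemma is that the same $\sigma$ works for every map.

\begin{Lemma}\label{free through}
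If $\alpha$ has rank $n$, then $R^{n\lceil\sigma q^\gamma\rceil}\mid F^e_*\alpha$ for all $e\gg0$.
\end{Lemma}

\begin{proof}
Over the fraction field of $R$, the identity of a vector space of dimension $n$ factors through $\alpha$. Clearing denominators, we see that multiplication by some nonzero $c\in R$ on $R^n$ factors through $\alpha$. So we may assume that $n=1$ and that $\alpha$ is multiplication by $c$ on $R$.

Let $a_e=\frk(F^e_*R)$ and $\mu_e=\mu(F^e_*(R/cR))$. Choose a surjection $\pi:F^e_*R\to R^{a_e}$, and put
\[
\E=\{\varphi\circ F^e_*\alpha\mid\varphi\in\Hom_R(F^e_*R,R)\}.
\]
The cokernel of $\pi\circ F^e_*\alpha$ is a quotient of $F^e_*(R/cR)$. Hence this map has rank at least $a_e-\mu_e$ after tensoring with any $\kappa(P)$. Its components lie in $\E$, so $\frk_{\E_P}(F^e_*R_P)\geq a_e-\mu_e$ for every $P$. By Theorem~\ref{E-splitting},
\[
\frk_\E(F^e_*R)\geq a_e-\mu_e-d.
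\]
By Theorem~\ref{global invariants}, the right side divided by $q^\gamma$ tends to $\s(R)>\sigma$. Finally, a surjection $F^e_*R\to R^a$ with components in $\E$ factors through $F^e_*\alpha$ and has a section, so it gives $R^a\mid F^e_*\alpha$.
\end{proof}

We can now show that, after enough applications of Frobenius, a strict inequality of ranks forces a splitting. This is analogous to the comparison of projections in inductive limit $C^*$-algebras with slow dimension growth; see \cite{BDR}.

\begin{Theorem}\label{comparison}
Let $Y\in\add(G)$, and let $\alpha$ be a map of finitely generated $R$-modules with $\rank(\alpha)>\rank(Y)$. Then $F^e_*Y\mid F^e_*\alpha$ for all $e\gg0$.
\end{Theorem}

\begin{proof}
It suffices to find one such $e$. Apply Lemma~\ref{free through} to $1_Y$ and to $\alpha$. For $e\gg0$ and $a=\rank(Y)\lceil\sigma q^\gamma\rceil$ we obtain
\[
F^e_*Y\cong R^a\oplus Y_1\qquad\text{and}\qquad F^e_*\alpha\cong1_{R^a}\oplus\alpha_1.
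\]
Here $Y_1\in\add(G)$, and the assertion for $(Y_1,\alpha_1)$ implies the assertion for $(Y,\alpha)$. Moreover,
\begin{align*}
\rank(Y_1)&\leq(1-\sigma)q^\gamma\rank(Y),\\
\rank(\alpha_1)-\rank(Y_1)&=q^\gamma\big(\rank(\alpha)-\rank(Y)\big).
\end{align*}
So this step multiplies the ratio $\rank(Y)/(\rank(\alpha)-\rank(Y))$ by at most $1-\sigma$. After finitely many steps we may assume that
\begin{equation}\label{gap}
p^{e_0\gamma}\rank(Y)<\sigma\rank(\alpha).
\end{equation}

Now use Lemma~\ref{free through} once more and apply $F^{e_0}_*$. For $e\gg0$ this gives
\[
G^b\mid F^{e+e_0}_*\alpha,\qquad b=\rank(\alpha)\lceil\sigma q^\gamma\rceil.
\]
On the other hand, Lemma~\ref{small} gives
\[
F^{e+e_0}_*Y\mid G^{b'},\qquad b'=q^\gamma p^{e_0\gamma}\rank(Y)+d+1.
\]
By \eqref{gap}, $b'\leq b$ for $e\gg0$. Hence $F^{e+e_0}_*Y\mid F^{e+e_0}_*\alpha$.
\end{proof}

\subsection{The simplicity criterion}
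We now drop the standing assumptions.

\begin{Theorem}\label{count}
Let $R$ be an F-finite strongly F-regular domain with FFRT, and let $\delta\in D(R)$. If $n\rk(\delta)>1$, there are $\xi_i,\eta_i\in D(R)$ with
\[
\xi_1\delta\eta_1+\cdots+\xi_n\delta\eta_n=1.
\]
If $n\rk(\delta)<1$, there are none. In particular, $D(R)$ is simple.
\end{Theorem}

\begin{proof}
We may assume $\gamma>0$. Regard $\delta$ as an endomorphism of $Y=F^{e_1}_*R$ for some $e_1$, and let $\alpha=\delta^{\oplus n}:Y^n\to Y^n$. If $n\rk(\delta)>1$, then $\rank(\alpha)>\rank(Y)$. By Theorem~\ref{comparison}, there are $e$ and maps $\iota,\pi$ such that $\pi\circ F^e_*\alpha\circ\iota$ is the identity of $F^e_*Y$. The components $\eta_i$ of $\iota$ and $\xi_i$ of $\pi$ lie in $D^{(e+e_1)}$ and satisfy the equation.

For any $\xi_i$ and $\eta_i$, the left side has normalized rank at most $n\rk(\delta)$, which proves the second assertion. Finally, $F^e_*R$ is torsion-free, so every nonzero operator has positive normalized rank. It therefore generates the unit ideal.
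\end{proof}

\begin{Theorem}\label{converse}
Let $R$ be an F-finite domain. If $D(R)$ is simple, then $R$ has FFRT. If $R$ is F-pure, then $D(R)$ is simple if and only if $R$ is strongly F-regular and has FFRT.
\end{Theorem}

\begin{proof}
Suppose that $D(R)$ is simple. Choose a nonzero $R$-linear map $F_*R\to R$, and let $\theta\in D^{(1)}$ be its composite with the Frobenius map $R\to F_*R$. Then $\theta\neq0$, so $1=\sum_i\xi_i\theta\eta_i$ with all $\xi_i,\eta_i$ in some $D^{(e_1)}$, where $e_1\geq1$.

For $e\geq e_1$ this is an identity in $\End_R(F^e_*R)$, and there $\theta$ factors as
\[
F^e_*R\to F^{e-1}_*R\to F^e_*R.
\]
Hence $F^e_*R\in\add(F^{e-1}_*R)$ for all $e\geq e_1$. The module $\bigoplus_{e<e_1}F^e_*R$ shows that $R$ has FFRT.

Suppose in addition that $R$ is F-pure. We obtain strong F-regularity as in \cite{Sm}. Given $0\neq c\in R$, write $1=\sum_i\xi_ic\eta_i$ in some $D^{(e)}$ with $e>0$. The operator $z\mapsto\sum_i\xi_i(z\eta_i(1))$ lies in $D^{(e)}$ and sends $c$ to $1$. Its composite with a splitting of $R\to F^e_*R$ sends $F^e_*c$ to $1$.

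The remaining implication is Theorem~\ref{count}.
\end{proof}

\begin{Corollary}\label{summand simple}
Let $R$ be an F-finite domain and $R\to S$ a pure homomorphism. Suppose that $S$ is regular, or that $S$ is an F-finite F-pure domain with $D(S)$ simple. Then $D(R)$ is simple. For each nonzero $c\in R$, the equation $\xi_1c\eta_1+\xi_2c\eta_2=1$ has a solution in $D(R)$.
\end{Corollary}

\begin{proof}
In the second case, $S$ is strongly F-regular with FFRT by Theorem~\ref{converse}. In both cases, $R$ is then strongly F-regular with FFRT by Lemma~\ref{SFR} and Theorem~\ref{descent}. Apply Theorem~\ref{count}, noting that $\rk(c)=1$.
\end{proof}

\begin{Remark}
One term does not suffice unless $c$ is a unit. Surjective endomorphisms of $F^e_*R$ are invertible, so $\xi c\eta=1$ forces multiplication by $c$ to be bijective.
\end{Remark}

Strongly F-regular rings without FFRT are known. An example of Singh and Swanson \cite{SS} is one, as observed in \cite{TT}, and Alhazmy and Katzman \cite{AK} studied FFRT for hypersurfaces of the form $uv=f$. By Theorem~\ref{converse}, no such domain has a simple ring of differential operators. The openness statement in Proposition~\ref{local global}, combined with a computation of Katzman, yields an example of dimension three.

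\begin{Example}\label{threefold}
Let $k$ be an F-finite field, for instance an algebraically closed one, containing an element $t$ transcendental over $\F_p$. Put
\[
f=xy(x-y)(x-ty),\qquad R_k=k[x,y,u,v]/(uv-f).
\]
We show that the domain $R_k$ is strongly F-regular and does not have FFRT. By Theorem~\ref{converse}, $D(R_k)$ is then not simple.

The hypersurface is smooth away from the origin, and in particular where $u\neq0$. In the polynomial ring,
\[
u(uv-f)^{q-1}=\sum_{i=0}^{q-1}u^{q-i}v^{q-1-i}f^i.
\]
The coefficient of $u^{q-1}v^{q-2}$ is $f$, which is not in $(x^q,y^q)$ for $q\geq4$. So this element is not in $(x^q,y^q,u^q,v^q)$. By Glassbrenner's criterion \cite{Gl}, $R_k$ is strongly F-regular at the origin, and hence everywhere.

Suppose that $R_k$ has FFRT. The map $R_{\F_p(t)}\to R_k$ is faithfully flat, so $R_{\F_p(t)}$ has FFRT by Theorem~\ref{descent}(2). Let
\[
A=\F_p[t,x,y],\qquad B=A[u,v]/(uv-f),\qquad I=(x,y,u,v)B.
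\]
The ring $B_I$ is a localization of $R_{\F_p(t)}$. By Proposition~\ref{local global}, $B_g$ has FFRT for some $g\notin I$. Let $G$ be a module as in Definition~\ref{FFRT} for $B_g$. Then $F^e_*(B_g/I^{[q]}B_g)\in\add(G/IG)$ for all $e$, where $I^{[q]}=(x^q,y^q,u^q,v^q)B$. So the modules $B_g/I^{[q]}B_g$ have only finitely many associated primes in total. Since $B/I=\F_p[t]$, only finitely many primes contain both $I$ and $g$. Thus the modules $B/I^{[q]}$ also have only finitely many associated primes in total.

Grade $B$ by $\deg A=0$, $\deg u=1$, and $\deg v=-1$. The component of $B/I^{[q]}$ of degree $q-1$ is isomorphic to $A/(x^q,y^q,f)$. Katzman \cite{Ka} proved that the modules $A/(x^q,y^q,f)$ have infinitely many associated primes in total. Apart from $(x,y)$, these have the form $(x,y,\pi)$ with $\pi\in\F_p[t]$ irreducible. Each such $\pi$ is a zerodivisor on some $B/I^{[q]}$, so the maximal ideal $I+\pi B$ is associated to that module. This is a contradiction.
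\end{Example}

\begin{Remark}
Dimension three is the least possible for domains of finite type over an algebraically closed field. A strongly F-regular ring of dimension at most one is regular. In dimension two, the completions at closed points are quotients of a power series ring by finite linearly reductive group schemes \cite{LMM}, so they are direct summands of regular rings. Theorem~\ref{descent}, Proposition~\ref{local global}, and Theorem~\ref{count} then show that $D(R)$ is simple.
\end{Remark}

\end{document}
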